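# Optimal-Stretch Dynamic Spanners against an Adaptive Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$, we maintain a $(2k-1)$-spanner with $\tilde O(n^{1+1/k})$ edges under edge insertions and deletions, in $\tilde O(n^{1/k})$ worst-case time per update. The algorithm is randomized and succeeds against an adversary that sees its entire state. The stretch–size tradeoff is optimal up to polylogarithmic factors under the Erdős girth conjecture. Against an adaptive adversary, this tradeoff was previously known with $o(n)$ update time only for stretch 3. We also obtain polylogarithmic worst-case update time at the same size, with stretch $O(k\log\log n)$. The first result extends to fault-tolerant spanners of near-optimal size.

## 1. Introduction

Graphs are simple, undirected and unweighted, and $\tilde O$ hides a fixed power of $\log n$. A subgraph $H\subseteq G$ is a *$t$-spanner* if $\mathrm{dist}_H\le t\cdot\mathrm{dist}_G$. It suffices to check this for the endpoints of each edge.

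Against an oblivious adversary, a $(2k-1)$-spanner with $\tilde O(n^{1+1/k})$ edges can be maintained in polylogarithmic amortized time [BKS12, FG19]. Beimel et al. [BKM+22, Open Question 4.8] asked whether the same is possible against an adaptive adversary. The best adaptive results I know of are listed below. Times are worst-case unless marked otherwise.

| Source | Stretch | Size | Update time |
|---|---|---|---|
| [AFI06], deterministic | $5$ | $O(n^{4/3})$ | $O(n)$ amortized |
| [BSS22], deterministic | $3$ | $O(n^{3/2})$ | $\tilde O(\sqrt n)$ |
| [BSS22], deterministic | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\mathrm{poly}(n)$ |
| [BBP+22, MPS25] | $\mathrm{polylog}\,n$ | $\tilde O(n)$ | $\tilde O(1)$ |
| [CP26], deterministic | $k^{19}2^{O(1/\delta^6)}$ | $n^{1+O(1/k)}$ | $n^{O(\delta)}$ |
| **Theorem 1** | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\tilde O(n^{1/k})$ |
| **Theorem 2** | $O(k\log(1/\delta))$ | $\tilde O(n^{1+1/k})$ | $\tilde O(n^{\delta})$ |

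The result of Chuzhoy and Parter [CP26] requires $512\le k\le(\log n)^{1/49}$ and $1/k\le\delta\le1/400$. The analogous question for spectral sparsifiers was recently settled in [PYZ26].

### Model and results

The graph $G$ starts empty. The adversary is computationally unbounded and sees all random bits drawn so far. "With high probability" (whp) means with probability at least $1-n^{-c}$, for any prescribed constant $c$. The size and stretch guarantees hold whp after each update, and hence throughout any polynomially long sequence. The spanner is stored explicitly, so the update time also bounds the number of changes to it.

Call a subgraph $G'\subseteq G$ *$f$-faulty* if $\deg_{G'}(v)\ge\deg_G(v)-f$ for all $v\in V(G')$. Call $H$ an *$f$-resilient $t$-spanner* if $H\cap G'$ is a $t$-spanner of every $f$-faulty $G'$. This covers the failure of any $f$ vertices, and of any edge set of maximum degree $f$. Taking $G'=G$ shows that $H$ is also an ordinary $t$-spanner.

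**Theorem 1.** For all integers $k\ge1$ and $1\le f\le n$, one can maintain an $f$-resilient $(2k-1)$-spanner of a fully dynamic graph against an adaptive adversary, with
$$\tilde O(f^{1-1/k}n^{1+1/k})\text{ edges}\quad\text{and}\quad \tilde O((n/f)^{1/k})\text{ worst-case update time.}$$
For a static graph with $m$ edges, such a spanner can be computed in $\tilde O(m)$ time.

**Theorem 2.** For every integer $k\ge1$ and every $1/\log n\le\delta\le1/2$, one can maintain an $O(k\log(1/\delta))$-spanner with $\tilde O(n^{1+1/k})$ edges against an adaptive adversary, in $\tilde O(n^\delta)$ worst-case update time. In particular, stretch $O(k\log\log n)$ is achievable in polylogarithmic time.

Theorem 1 answers the question of [BKM+22] for $k=\Omega(\log n/\log\log n)$. Theorem 2 answers it for all $k$ up to a factor $O(\log\log n)$ in the stretch.

For fixed $k$, the size in Theorem 1 is unconditionally optimal for resilient spanners, up to polylogarithmic factors [BL26]. For bounded-degree faults, the earlier construction of near-optimal size was static and took large polynomial time [BHP24]. For vertex faults, a static near-linear-time construction is due to Parter [Par22].

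Two problems remain open. Our algorithms are Monte Carlo, whereas that of [CP26] is deterministic. Also, for small $k$ we do not obtain stretch exactly $2k-1$ together with polylogarithmic time.

### Method

We use no expander or router decomposition. Instead, we certify an edge by showing that short random walks from its endpoints have overlapping distributions.

1. A clustering experiment certifies many edges in near-linear time (§3). It is a variant of Baswana–Sen clustering [BS07], with correlated sampling in the style of [KT02].
2. The spanner consists of a few random edges at each vertex, refreshed over time, as in [BBP+22]. The overlap persists even if the adversary chooses among polynomially many samples separately at every vertex (§4). This is the main technical step.
3. Each deletion launches rotor-router walks [HP10], which mark every edge whose certificate may be endangered (§5).
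4. Marked edges are treated as new insertions (§6).

## 2. Setup

Logarithms are base 2. Let $C$ be a sufficiently large constant, depending on $c$. We use integer parameters $f\ge 1$ and $1\le h\le\mathrm{polylog}\,n$, together with integers
$$L=\lceil Ch\log n\rceil,\qquad \Lambda\ge L,\qquad R=\Lambda L^3,\qquad d\ge f\Lambda L^8 .$$
Our size bounds are always at least $nd$. We may therefore assume $d<n$, since otherwise $H=G$ suffices.

We use two tail bounds. The first is a form of Chernoff's bound. If $Z$ is a sum of independent variables in $[0,b]$, with $\mathbb EZ\le\mu$, and $0<\eta\le1$, then
$$\Pr[Z\ge(1+\eta)\mu+t]\le e^{-\eta t/(2b)}.\tag{1}$$

The second is the self-bounding inequality of McDiarmid and Reed [MR06]. Let $Z\ge0$ be a function of independent variables. For each $s$, let $Z_s$ be a function of all the variables except the $s$-th. If $0\le Z-Z_s\le1$ and $\sum_s(Z-Z_s)\le2Z$ always hold, then
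$$\Pr[Z\le\mathbb EZ-t]\le\exp\!\Big(-\frac{t^2}{4\,\mathbb EZ+2t/3}\Big).\tag{2}$$

**Pieces and samples.** A *piece* is a graph $J$ on at most $n$ vertices with minimum degree at least $d$. Its *nodes* are the pairs $(x,j)$ with $x\in V(J)$ and *level* $0\le j\le h$.

A *sample* $S$ gives each node $(x,j)$ with $j\ge1$ a list of $d$ neighbors of $x$. It is *fresh* if all entries are independent and uniform. A given neighbor occurs at least $L$ times in a fresh list with probability at most $1/L!$. Hence, whp, in any polynomial number of fresh lists,
$$\text{every neighbor occurs at most }L\text{ times per list.}\tag{3}$$

The *$S$-walk* moves from $(x,j)$ to $(x',j-1)$, where $x'$ is a uniformly random entry of the list of $(x,j)$. Let $Q^S_{x,j}(w)$ be the probability that the walk from $(x,j)$ ends at $(w,0)$.

**Overlap.** A *triple* is $\tau=(v,u,i)$ with $uv\in E(J)$ and $1\le i\le h$. Each edge thus has $2h$ triples. Define
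$$\Phi_\tau(S)=\sum_w\min\{Q^S_{u,i-1}(w),\ \Lambda Q^S_{v,i}(w)\}\in[0,1].$$
If $\Phi_\tau(S)>0$, the sampled edges connect $u$ to $v$ in at most $2h-1$ steps. Call $\tau$ *good* if $\mathbb E\Phi_\tau(S)\ge1/(16h)$ for a fresh $S$.

**Covers.** A *cover* of a graph consists of a family of pieces, which are subgraphs of it, and a set of *leftover* edges, such that:

- every edge is leftover or has a good triple in some piece;
- every edge lies in $\tilde O(1)$ pieces.

Its *cost* is the number of leftover edges plus $d\sum_J|V(J)|$.

Sections 4–6 prove the following reduction.

**Proposition 3.** Suppose that for every graph with $m$ edges on at most $n$ vertices, a cover of cost at most $W$ can be found whp in $\tilde O(m)$ time. Then an $f$-resilient $(2h-1)$-spanner with $\tilde O(W+\Lambda)$ edges can be maintained against an adaptive adversary in $\tilde O(\Lambda)$ worst-case update time. For a static graph, it can be computed in $\tilde O(m)$ time.

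## 3. Finding good triples

Fix a piece $J$. One *run* of the experiment draws a fresh sample $S$ and independent rate-one exponential variables $\xi_{j,w}$, for $1\le j\le h$ and $w\in V(J)$. It then labels the nodes.

Set $\ell_0(x)=x$. For $j\ge1$, let $p_{x,j}(w)$ be the fraction of entries $x'$ in the list of $(x,j)$ with $\ell_{j-1}(x')=w$. Set
$$\ell_j(x)=\operatorname*{argmin}_{w:\,p_{x,j}(w)>0}\ \frac{\xi_{j,w}}{p_{x,j}(w)}.$$
Given $S$ and the lower levels, the minimizer has distribution $p_{x,j}$, and the minimum value is exponential with rate one. The triple $(v,u,i)$ *passes* if
$$p_{v,i}(\ell_{i-1}(u))\ge1/\Lambda .$$

Since $d|V(J)|\le2|E(J)|$, a run tests all triples in $\tilde O(|E(J)|)$ time. Using $O(\log n)$ bits of precision changes no comparison, whp.

**Lemma 4.** $\Pr[\tau\text{ passes}]\le\mathbb E\Phi_\tau(S)$.

*Proof.* By induction on $j$,
$$\Pr[\ell_j(x)=w\mid S]=\mathbb E[p_{x,j}(w)\mid S]=Q^S_{x,j}(w).$$
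Condition on $S$, and consider the event that $\ell_{i-1}(u)=w$ and $p_{v,i}(w)\ge1/\Lambda$. Its probability is at most $Q^S_{u,i-1}(w)$. By Markov's inequality it is also at most $\Lambda Q^S_{v,i}(w)$. Sum over $w$ and average over $S$. ∎

Perform $L$ independent runs, and *certify* each triple that passes in at least a $3/(32h)$ fraction of them. By Chernoff bounds, whp every certified triple is good, and every triple with passing probability at least $1/(8h)$ is certified. Averaging gives the following.

**Corollary 5.** If a uniformly random triple passes with probability at least $1/(4h)$, then whp at least a $1/(8h)$ fraction of the edges have a certified triple.

### The trace of a run

For the analysis, give each node $(x,j)$ with $j\ge1$ a *parent*. This is the entry at a uniformly random list position among those whose entry $x'$ satisfies $\ell_{j-1}(x')=\ell_j(x)$. Let $\mathcal F_j$ denote all randomness at levels at most $j$, including the parents.

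Given $\mathcal F_{j-1}$ and the level-$j$ lists, the label $\ell_j(x)$ has distribution $p_{x,j}$. The parent's position is therefore uniform among all $d$ positions.

Let $\pi(x)=\deg_J(x)/(2|E(J)|)$. Draw $x_h\sim\pi$ independently of the run, and let $x_{j-1}$ be the parent of $(x_j,j)$. All nodes $(x_j,j)$ of this *trace* have the same label $w^*=x_0$. Put $p_j=p_{x_j,j}(w^*)$. Finally, let $q_{x,j}(w)$ be the fraction of *all* neighbors $x'$ of $x$ with $\ell_{j-1}(x')=w$.

**Lemma 6.** For every $1\le j\le h$:

(a) $x_j$ has distribution $\pi$ and is independent of $\mathcal F_j$.

(b) Given $\mathcal F_{j-1}$, the pair $(x_j,x_{j-1})$ is a uniformly random oriented edge. Given this pair as well, $dp_j$ is distributed as $1+\mathrm{Bin}(d-1,q_{x_j,j}(w^*))$.

(c) $\Pr[\xi_{j,w^*}>Lp_j]=e^{-L}$.

(d) $\Pr[p_j\ge2/\Lambda]\le\Pr[(v,u,j)\text{ passes}]$, where $(v,u)$ is a uniformly random oriented edge independent of the run.

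*Proof.* Statement (a) holds for $j=h$. Suppose it holds for $j$. Given $\mathcal F_{j-1}$, the parent's position is uniform and independent of the list. The parent is thus a uniform neighbor, and the other $d-1$ entries remain independent and uniform. This proves (b) for $j$, and hence (a) for $j-1$.

By (a), $\xi_{j,w^*}/p_j$ is the minimum value at an independently chosen node. This gives (c).

For (d), condition on $\mathcal F_{j-1}$ and the oriented edge. The count used in the test is $\mathrm{Bin}(d,q)$, with the same $q$ as in (b). It can be coupled to be at least $dp_j-1$, and $1/d\le1/\Lambda$. ∎

### Proof of Theorem 1, assuming Proposition 3

We may assume $k\le\lceil\log n\rceil$, since a larger $k$ changes the size and time bounds only by constant factors. Take
$$h=k,\qquad \Lambda=\lceil8L(n/f)^{1/k}\rceil,\qquad d=f\Lambda L^8 .$$

Consider a trace in any piece. Level-0 labels are distinct, so (3) gives $p_1\le L/d\le2/(f\Lambda)$ whp. By Lemma 6(c), whp $\xi_{j,w^*}\le Lp_j$ for all $j$. If in addition every $p_j$ is less than $2/\Lambda$, then
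$$\xi_{1,w^*}\le\frac{2L}{f\Lambda}\qquad\text{and}\qquad\xi_{j,w^*}\le\frac{2L}{\Lambda}\quad(2\le j\le k).$$
The probability that any vertex at all satisfies these inequalities is at most $(n/f)(2L/\Lambda)^k\le1/4$. Hence $\sum_j\Pr[p_j\ge2/\Lambda]\ge1/2$. By Lemma 6(d), Corollary 5 applies to every piece.

To build a cover, repeat the following round until no edge remains.

1. Repeatedly remove any vertex of degree less than $d$, declaring its edges leftover.
2. Record the remaining graph, if nonempty, as a piece. Perform $L$ runs on it, and remove from the working graph the edges that have a certified triple.

Whp there are at most $L$ rounds, since each removes at least a $1/(8h)$ fraction of the edges. Every vertex is removed only once, so there are at most $nd$ leftover edges. The time is $\tilde O(m)$, and the cost is at most
$$(L+1)nd=\tilde O(f^{1-1/k}n^{1+1/k}).$$
Proposition 3 now gives the theorem. ∎

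## 4. Overlap survives adversarial resampling

Give every node $z=(x,j)$ with $j\ge1$ an independent infinite *stream* of independent uniform neighbors of $x$. Let $N=n^3$. An *offset map* $\sigma$ assigns each such node a number in $\{0,\dots,N-1\}$. In the sample $S^\sigma$, the list of $z$ consists of stream entries $\sigma(z)+1,\dots,\sigma(z)+d$.

**Lemma 7.** Whp, $\Phi_\tau(S^\sigma)\ge1/(32h)$ for every good triple $\tau$ and every offset map $\sigma$ simultaneously.

There are too many offset maps for a direct union bound. We instead reveal lists in decreasing order of influence, in the spirit of fingerprint arguments [KW82]. When nodes of influence about $\theta$ are revealed, only $O(h/\theta)$ offsets have mattered so far, and the concentration exponent is also proportional to $1/\theta$.

*Proof.* It suffices to treat one good triple $\tau=(v,u,i)$ and then take a union bound over triples. In this proof, "node" means a node of positive level. Put
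$$\varepsilon=L^{-3},\qquad\gamma=\varepsilon/(6h\Lambda).$$

**States.** A *state* consists of a set of *exposed* nodes with fixed lists, and a factor $r(z)\in[0,1]$ for every node.

Given a state, fill the unexposed nodes with fresh lists and consider the walks from $(u,i-1)$ and $(v,i)$. A walk that visits $z$, including as its starting node, is stopped there with probability $1-r(z)$. Given all the lists, let $A(w)$ and $B(w)$ be the probabilities that the respective walks reach $(w,0)$.

The *value* of the state is
$$\Psi=\mathbb E\sum_w\min\{A(w),\Lambda B(w)\}\in[0,1],$$
where the expectation is over the fresh lists. The *weight* $\omega(z)$ is the probability of visiting $z$ and not being stopped there, averaged over the two walks and the fresh lists.

The weights on each level sum to at most 1. The weight of $z$ depends only on $r(z)$ and on higher levels. Lowering $r(z)$ raises no weight. Moreover, since $\Lambda\ge1$,
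$$\text{lowering }r(z)\text{ so that }\omega(z)\text{ drops by }t\text{ lowers }\Psi\text{ by at most }2\Lambda t.\tag{4}$$

**One exposure.** Let $X$ be a set of unexposed nodes on one level, each of weight at most $3\theta$. Expose them with fresh lists, obtaining a random value $\Psi'$ and random weights $\omega'$. We claim that, for every set $Y$ of nodes on a single level,
$$\Pr[\Psi'<\Psi-\varepsilon]\le e^{-L^2/(30\theta)},\tag{5}$$
$$\Pr[\omega'(Y)>(1+1/h)\,\omega(Y)+\gamma]\le e^{-L^2/(30\theta)}.\tag{6}$$

A walk uses at most one of the $d|X|$ new list positions. Hence $\omega'(Y)$ is a nonnegative constant plus a sum of independent variables in $[0,3\theta/d]$, and its mean is $\omega(Y)$. By (1), the probability in (6) is at most $e^{-\gamma d/(6h\theta)}$. This proves (6), because $d\ge\Lambda L^8$.

For the same reason, we can write $A=A_0+\sum_sA_s$ and $B=B_0+\sum_sB_s$. Here $s$ ranges over the new positions, $A_s$ and $B_s$ account for walks using position $s$, and $A_0$ and $B_0$ account for walks using none.

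Define $\Psi'_s$ like $\Psi'$, but with $A-A_s$ and $B-B_s$ in place of $A$ and $B$. It does not depend on the entry at position $s$, and
$$0\le\Psi'-\Psi'_s\le b,\qquad\text{where }b=6\Lambda\theta/d .$$
At every $w$ where $A(w),B(w)>0$,
$$\min\{A-A_s,\ \Lambda(B-B_s)\}\ \ge\ \min\{A,\Lambda B\}\Big(1-\frac{A_s}{A}-\frac{B_s}{B}\Big).$$
Summing over $s$ and $w$ and taking expectations gives $\sum_s(\Psi'-\Psi'_s)\le2\Psi'$. Also $\mathbb E\Psi'=\Psi\le1$. Applying (2) to $\Psi'/b$ bounds the probability in (5) by $e^{-\varepsilon^2/(5b)}\le e^{-L^2/(30\theta)}$.

**The exposure process.** Given $\sigma$, start with nothing exposed and $r\equiv1$. The initial value is at least $1/(16h)$, because $\tau$ is good.

Run *phases* $\theta=1,\frac12,\frac14,\dots$, ending with the first $\theta\le n^{-7}$. In phase $\theta$, do the following for each level $j=h,h-1,\dots,1$.

- *Trim.* For each unexposed level-$j$ node of weight more than $3\theta$, lower its factor until its weight is $3\theta$.
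- *Expose.* Expose all unexposed level-$j$ nodes of weight more than $\theta/2$, using their lists in $S^\sigma$.

Processing a level does not affect weights on higher levels. So all unexposed weights are at most $\theta/2$ after phase $\theta$, and at most $\theta$ before it. Each exposure step reveals at most $2/\theta$ nodes. By the end of phase $\theta$, at most $4h/\theta$ nodes have been exposed in total.

Call an exposure step in phase $\theta$ *typical* if the event in (5) does not occur, and the event in (6) does not occur for any single-level set $Y$ with $|Y|\le1/\theta$.

**Whp every step is typical, for all $\sigma$.** Within a step, order the nodes by a fixed rule. Through phase $\theta$, the process depends on $\sigma$ only through the sequence of offsets of the exposed nodes, in order of exposure.

Fix a sequence in $\{0,\dots,N-1\}^{4h/\theta}$, and run the process giving the $t$-th exposed node the $t$-th offset. The set to be exposed next is determined by the lists already exposed. Conditional on the history, its lists are therefore fresh, so (5) and (6) apply.

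Take a union bound over the sequences, the $h$ steps of the phase, and the sets $Y$. The probability that some $\sigma$ has an atypical step in phase $\theta$ is at most
$$N^{4h/\theta}\cdot h\cdot\big(1+h(n+1)^{1/\theta}\big)\cdot e^{-L^2/(30\theta)}\le e^{-L}.$$
There are $O(\log n)$ phases, so the assertion follows.

**The total loss.** Fix any $\sigma$, and assume that all steps are typical. Each exposure lowers the value by at most $\varepsilon$.

Let $Y$ be the set of nodes trimmed in some step of phase $\theta$. Then $|Y|\le1/\theta$, and $\omega(Y)\le\theta|Y|$ held at the start of the phase. At most $h$ typical exposures have occurred since then. Just before the trimming, therefore,
$$\omega(Y)\le(1+1/h)^h(\theta|Y|+h\gamma)\le3\theta|Y|+3h\gamma .$$
The trimming removes weight at most $3h\gamma$. By (4), it lowers the value by at most $\varepsilon$.

There are at most $L$ steps of each kind. At the end, set $r(z)=0$ for all unexposed nodes. By (4), this costs at most $\Lambda hn\cdot n^{-7}\le\varepsilon$, since $\Lambda,h,L<n$.

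The surviving walks now use only lists of $S^\sigma$, so the final value is at most $\Phi_\tau(S^\sigma)$. Thus
$$\Phi_\tau(S^\sigma)\ge\frac1{16h}-(2L+1)\varepsilon\ge\frac1{32h}.\qquad∎$$

## 5. Handling deletions

The piece $J$ never changes. A deleted edge is only recorded as *dead*, and all degrees, neighbors and streams refer to the original $J$.

Every node $(x,j)$ with $j\ge1$ stores a list, initially the first $d$ entries of its stream. Later entries are drawn only when needed. The node also stores its own pointer into a cyclic order of the edges of $J$ at $x$.

When a *token* arrives at $(x,j)$, the node acts as follows.

1. It drops the oldest entry of its list and appends the next stream entry.
2. It *marks* the edge $xx'$ under its pointer, whether dead or not, and advances the pointer. Marks are permanent.
3. If $j<h$, it sends the token along $xx'$ to $(x',j+1)$. Otherwise the token disappears.

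When an edge $xx'$ first dies, we create tokens. For each $1\le j\le h$, we let $R$ tokens arrive along $xx'$ at $(x,j)$, and another $R$ at $(x',j)$. All tokens are followed until they disappear.

A deletion takes $O(h^2R)=\tilde O(\Lambda)$ token moves. Fewer than $N$ tokens are ever created, because $hR<n$. So the current sample is always $S^T$, where $T(z)$ counts the tokens that have arrived at $z$. In particular, Lemma 7 applies to it. Put $T(x,0)=0$.

Let $\kappa(x,j)$ be the probability that the walk from $(x,j)$, using the current lists, traverses a dead edge.

**Lemma 8.** Against any adaptive adversary, whp, after every deletion and for every node,
$$R\,\kappa(x,j)\le(1+1/h)^j\Big(\frac{T(x,j)}{\deg x}+j(L+2)\Big).$$

*Proof.* Fix a node $z=(x,j)$ with $j\ge1$ and a number $t<N$. Suppose exactly $t$ tokens have arrived at $z$. Let $y(e)$ count those that arrived along $e$. Let $y_0(e)$ be the same count restricted to the first $\max\{t-d,0\}$ tokens.

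The current list consists of stream entries $t+1,\dots,t+d$. The function $y_0$ is either zero or determined before any of these entries is drawn. Conditional on $y_0$, the sum of $\min\{y_0(e),R\}$ over the list is thus a sum of independent variables in $[0,R]$, with mean at most $dt/\deg x$.

By (1), this sum is at most $(1+1/h)\,dt/\deg x+d$, except with probability $e^{-d/(2hR)}$. By (3), each of the at most $d$ remaining tokens adds at most $L$ to the sum. A union bound over $z$ and $t$ shows that whp, at all times,
$$\frac1d\sum_{x'\text{ in the list of }z}\min\{y(xx'),R\}\le(1+1/h)\frac{T(z)}{\deg x}+L+1.\tag{7}$$

Now use induction on $j$; the case $j=0$ is trivial. The quantity $R\kappa(x,j)$ is an average over list entries $x'$. The term for $x'$ is $R$ if $xx'$ is dead, and $R\kappa(x',j-1)$ otherwise. We claim that this term is at most
$$(1+1/h)^{j-1}\big(\min\{y(xx'),R\}+1+(j-1)(L+2)\big).$$

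This is immediate if $y(xx')\ge R$. Otherwise $xx'$ is not dead. Cyclic forwarding gives $T(x',j-1)/\deg x'\le y(xx')+1$, so the claim follows from the induction hypothesis. Averaging over the list and using (7) completes the induction. ∎

**Lemma 9.** Whp the following holds at all times. Let $G$ be any graph containing all non-dead edges of $J$, and let $G'\subseteq G$ be $f$-faulty. If $uv\in E(G')$ is unmarked and has a good triple in $J$, then $G'$ contains a $u$–$v$ path of length at most $2h-1$ made of edges in the current lists.

*Proof.* Let $\tau=(v,u,i)$ be the good triple. Since $uv$ is unmarked, no pointer at $u$ or $v$ has completed a cycle. So $T(u,i-1)<\deg u$ and $T(v,i)<\deg v$. By Lemma 8, each of the two walks uses a dead edge with probability at most
$$\frac{3(1+h(L+2))}{R}\le\frac{12h}{\Lambda L^2}.$$

As long as a walk stays in $G'$, at most $f$ edges at its current vertex lie in $E(G)\setminus E(G')$. By (3), these occupy at most $fL$ list positions. Each walk therefore leaves $G'$ with probability at most
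$$\frac{12h}{\Lambda L^2}+\frac{hfL}{d}\le\frac{13h}{\Lambda L^2}.$$

Discarding the walks that leave $G'$ lowers the overlap by at most
$$(1+\Lambda)\frac{13h}{\Lambda L^2}<\frac1{32h}.$$
By Lemma 7, positive overlap remains. Hence some vertex is reached inside $G'$ from $u$ in $i-1$ steps and from $v$ in $i$ steps. ∎

A *decremental structure* for an edge set $E'$ consists of a cover of $E'$, with the process above running in each piece. Its *output* consists of the leftover edges and all edges in the current lists, a total of at most $hW$ edges.

The structure is built in $\tilde O(|E'|)$ time, because $d|V(J)|\le2|E(J)|$ for each piece. A deletion is passed to the $\tilde O(1)$ pieces containing the edge. It takes $\tilde O(\Lambda)$ time and marks $\tilde O(\Lambda)$ edges.

These time bounds can be made unconditional. If the cover algorithm exceeds its time bound, or its bound on the number of pieces per edge, we declare all edges leftover.

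With no deletions, Lemma 9 proves the static part of Proposition 3.

## 6. The fully dynamic algorithm

We use the logarithmic method with background rebuilding [BS80, Ove83]. Only deletions from $G$ create tokens, so reinserting a marked edge causes no further marks.

Number the updates as steps $1,2,\dots$. The following pairs are *raised* in step $t$:

- the edge inserted in step $t$, if any;
- every edge marked during step $t$ by any structure;
- the next pair in a fixed cyclic order of all vertex pairs.

A *block* is an interval of steps $(a,a+b]$, where $b=2^j$ with $1\le j\le\lceil2\log n\rceil$, and $a\ge 0$ is a multiple of $b$. Each block gets a decremental structure, on the following schedule.

| Steps | Work |
|---|---|
| $(a+b,\ a+3b/2]$ | Scan the pairs raised in the block, keeping those that are edges of $G$ when scanned. Then build the structure on them. |
| $(a+3b/2,\ a+2b]$ | Replay the updates made after step $a+b$, two per step, passing deletions to the structure. |
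| $(a+2b,\ a+4b]$ | The structure is *active*. Pass each deletion to it immediately. |
| $(a+4b,\ a+5b]$ | Dismantle the structure. |

The spanner $H$ consists of the current edges of $G$ that were raised in the last four steps or lie in the output of an existing structure. We maintain it with reference counts in a balanced search tree. Outputs are added during building and removed during dismantling.

**Time and size.** At most four structures of each block length exist at once, and each processes at most two deletions per step. So $\tilde O(\Lambda)$ pairs are raised per step, regardless of the sizes of the structures.

A block of length $b$ therefore supplies $\tilde O(b\Lambda)$ edges. Building and dismantling its structure can be spread evenly, at $\tilde O(\Lambda)$ work per step. Summing over the $O(\log n)$ existing structures gives worst-case update time $\tilde O(\Lambda)$ and size $\tilde O(W+\Lambda)$.

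**Stretch.** Fix a step $t$. Each structure's input is fixed before it draws any randomness. So whp all active structures have valid covers and satisfy Lemma 9.

Let $e$ be a current edge, last raised in step $s$. The first and third raising rules give $t-s\le n^2$. If $t-s\le3$, then $e\in H$.

Otherwise, consider the blocks $(a_j,a_j+2^j]$ containing $s$. The first is active by step $s+4$, and the last stays active until at least step $s+n^2$. Consecutive active periods leave no gap, because
$$a_{j+1}+2\cdot2^{j+1}\le a_j+4\cdot2^j .$$
So the structure $D$ of one of these blocks is active at step $t$.

The edge $e$ has been present continuously since step $s$, because a reinsertion would have raised it again. It therefore belongs to the input of $D$. It is unmarked in $D$, because a mark would also have raised it after step $s$.

Any input edge of $D$ that is now absent from $G$ was deleted after being scanned, and so is dead in $D$. Thus either $e$ is leftover in $D$ and lies in $H$, or Lemma 9 applies to it. In both cases, for every $f$-faulty $G'$ containing $e$, the endpoints of $e$ are within distance $2h-1$ in $H\cap G'$.

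This proves Proposition 3 and completes the proof of Theorem 1. ∎

## 7. Faster updates: proof of Theorem 2

If $\delta>1/(2k)$, apply Theorem 1 with parameter $2k$ and $f=1$. Otherwise take $f=1$, $\alpha=1/(12k)$, and
$$h=1+\Big\lceil\frac2\alpha\ln\frac4\delta\Big\rceil,\qquad\Lambda=\lceil2n^\delta L^6\rceil,\qquad d=\lceil n^{2\alpha}\rceil\Lambda L^8 .$$
By Proposition 3, it suffices to find a cover of cost $\tilde O(n^{1+1/k})$ in near-linear time.

With this smaller $\Lambda$, few triples may pass. We show that in that case many edges can be moved into much smaller graphs, duplicating few vertices.

For a run on a piece, let $\nu_j(w)=\pi(\{x:\ell_j(x)=w\})$. Every nonzero such value is at least $n^{-2}$. Say that the triple $(v,u,j)$ *splits* if $w=\ell_{j-1}(u)$ satisfies
$$\nu_{j-1}(w)^\alpha\le\min\{2/\Lambda,\ 4q_{v,j}(w)\}.\tag{8}$$
All splitting triples of a run can be found in $\tilde O(|E(J)|)$ time.

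**Lemma 10.** In every piece, a uniformly random triple passes with probability at least $1/(4h)$, or splits with probability at least $1/(4h)$.

*Proof.* Consider the trace, and write $\nu_j=\nu_j(w^*)$. By Lemma 6(a), conditional on $\mathcal F_j$, the label $w^*$ equals $w$ with probability $\nu_j(w)$. Therefore
$$\Pr\Big[\nu_j<\frac{\nu_{j-1}}{L^2\xi_{j,w^*}}\Big]\le\mathbb E\sum_w\min\Big\{1,\frac{\nu_{j-1}(w)}{L^2\xi_{j,w}}\Big\}\le\frac{2+4\ln n}{L^2}\le\frac1L .$$
The middle step uses $\mathbb E\min\{1,\beta/\xi\}\le\beta(2+\ln(1/\beta))$, valid for a rate-one exponential $\xi$ and $0<\beta\le1$. It also uses $L<n$.

Combining this with Lemma 6(c), with probability at least $3/4$,
$$\nu_j\ge\frac{\nu_{j-1}}{L^3p_j}\qquad\text{for all }1\le j\le h.\tag{9}$$

Suppose that (9) holds and that $p_j<\min\{2/\Lambda,\ \nu_{j-1}^\alpha\}$ for every $j$. Since $2/\Lambda\le n^{-\delta}L^{-6}$,
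$$\frac{\nu_j}{\nu_{j-1}}\ge p_j^{-1/2}>\max\{\nu_{j-1}^{-\alpha/2},\ n^{\delta/2}\}.$$
The first term of the maximum gives
$$\log\frac1{\nu_{h-1}}\le(1-\alpha/2)^{h-1}\cdot2\log n\le\frac\delta2\log n .$$
The second term then gives $\nu_h>1$, which is impossible.

So with probability at least $3/4$, some $j$ satisfies either $p_j\ge2/\Lambda$ or $\nu_{j-1}^\alpha\le p_j<2/\Lambda$.

By Lemma 6(b) and (1), whp $p_j\le2q_{x_j,j}(w^*)+(L+1)/d$ for all $j$. In the second case we have $p_j\ge n^{-2\alpha}\ge L^8/d$, and hence $p_j\le4q_{x_j,j}(w^*)$. This means that $(x_j,x_{j-1},j)$ splits. Consequently
$$\sum_{j=1}^h\Big(\Pr[p_j\ge2/\Lambda]+\Pr[(x_j,x_{j-1},j)\text{ splits}]\Big)\ge\frac12 .$$
Whether a given level-$j$ triple splits is determined by $\mathcal F_{j-1}$. The lemma now follows from Lemma 6(b) and (d). ∎

**The cover algorithm.** On an input graph $F$, perform the rounds of §3 with one addition.

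In each round, choose the run and the level $j$ with the most splitting triples. For each edge having a splitting triple $(v,u,j)$ there, fix one such orientation. Remove the edge from the working graph and put it in a *child graph* $F_w$, where $w=\ell_{j-1}(u)$. Each round has its own child graphs. When no edges remain, recurse on all children.

Each round removes at least a $1/(8h)$ fraction of the edges of its piece, whp. In the first case of Lemma 10, this is Corollary 5. In the second case, each run has probability at least $1/(8h)$ of making at least a $1/(8h)$ fraction of the triples split, so whp one of the $L$ runs does. Hence each call has at most $L$ rounds.

Write $\nu(w)=\nu_{j-1}(w)$ for the chosen run and level. Every edge of $F_w$ has an endpoint labeled $w$, so by (8),
$$|E(F_w)|\le2\nu(w)|E(J)|\le|E(F)|/2 .$$
The recursion thus has depth $O(\log n)$, and the inputs at any one depth are edge-disjoint. The total time is $\tilde O(m)$, and each edge lies in $O(L\log n)$ pieces. Every edge ends up leftover or certified, so the result is a cover.

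**Its cost.** Define $\Gamma(F)=|V(F)|\,|E(F)|^{2\alpha}$, counting only non-isolated vertices.

Fix a round and a vertex $x$. Suppose $x\in V(F_w)$. By (8), one of the following holds:

- $w=\ell_{j-1}(x)$ and $\nu(w)^{2\alpha}\le2/\Lambda$;
- $\nu(w)^{2\alpha}\le8q_{x,j}(w)/\Lambda$.

Since $\sum_wq_{x,j}(w)=1$, the sum of $\nu(w)^{2\alpha}$ over the children containing $x$ is at most $10/\Lambda$. It follows that the children of one round satisfy
$$\sum_w\Gamma(F_w)\le\frac{20}{\Lambda}\,\Gamma(F).$$

Over at most $L$ rounds, the children have total potential at most $\Gamma(F)/2$. Summing over all recursive calls,
$$\sum_F|V(F)|\le\sum_F\Gamma(F)\le2n^{1+4\alpha}.$$
A call on $F$ contributes at most $(L+1)d|V(F)|$ to the cost. Since $6\alpha=1/(2k)$ and $\delta\le1/(2k)$, the total cost is
$$\tilde O(n^{1+6\alpha+\delta})\le\tilde O(n^{1+1/k}).$$
This proves Theorem 2. ∎

**Weighted graphs.** For edge lengths in $[1,U]$, run either algorithm separately on each length class $[(1+\epsilon)^i,(1+\epsilon)^{i+1})$, where $0<\epsilon\le1$. This multiplies the stretch by $1+\epsilon$ and the size by $O(1+\epsilon^{-1}\log U)$. Each update affects only one class.
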